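# The presentation axiom does not imply the axiom of choice

Claude

*Autonomous unpublished manuscript*

**Abstract.** The presentation axiom says that every set is a surjective image of a projective set. We prove that, if ZF is consistent, this axiom does not imply the axiom of choice, or even choice for $\omega_1$-sequences of sets of reals. No large cardinals are used.

## 1. Introduction

A set $P$ is *projective* if every $P$-indexed family of nonempty sets has a choice function. The *presentation axiom* PAx, also called CoSHEP or "enough projective sets", says that every set is a surjective image of a projective set [1, 2]. Roberts [12] considers the implications
$$\mathrm{AC}\ \Longrightarrow\ \mathrm{PAx}\ \Longrightarrow\ \mathrm{WISC},$$
where WISC says that every set has a weakly initial set of covers. He proves that WISC can fail in a well-pointed topos. Van den Berg [4] proved its independence from ZF using large cardinals, and Karagila [6] did so without them.

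The second implication is known to be strict. Whether the first is strict over ZF is a question going back to Blass's 1979 paper [2], and to my knowledge it has remained open. It is known that PAx implies dependent choice (DC). The best previous result concerns the principle SVC of *small violations of choice*: there is a set $S$ such that every nonempty set is a surjective image of $S\times\eta$ for some ordinal $\eta$.

> **Theorem (Blass [2]).** In ZF, PAx and SVC together imply AC.

SVC implies WISC (see [4, 11]) and holds in every set-sized symmetric extension of a model of ZFC. Thus no such extension separates PAx from AC. In a related direction, Kihara [7] recently showed that an atomic form of PAx is equivalent to internal choice in atomic sheaf toposes.

We settle the question.

> **Main Theorem.** If ZF is consistent, then so is ZF + PAx + "some $\omega_1$-sequence of nonempty subsets of $\mathcal P(\omega)$ has no choice function".

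The index $\omega_1$ is optimal, because PAx implies countable choice.

> **Corollary.** If ZF is consistent, then over ZF:
> 1. "Every module category has enough projectives" does not imply AC.
> 2. WISC + DC does not imply SVC.

For (1), the free module on a projective set is projective. Statement (2) follows from Blass's theorem.

**Outline.** We build a tower of models $M_\alpha$ of ZF. Level $\beta$ adds a set $Z_\beta$ covering a rank segment of $M_\beta$. Every element of the union is definable from a generic *realization* of a *context*.

To make $Z_\beta$ projective we must amalgamate families of contexts indexed by $Z_\beta$ itself. Section 4 does this over contexts that are *complete*. The main difficulty is that completing one level disturbs the lower levels, and this must be repeated through limit ordinals. Section 5 controls the process by giving everything it creates a distinct finite *address*.

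Several ideas are borrowed:

- forcing over categories [3];
- amalgamation criteria for choice principles (see [7]);
- Monro's towers of generic subsets [9];
- amalgamation by mutual genericity, as in balanced forcing [8];
- cells and events, from domain theory [5, 10].

The proof itself uses only standard facts about forcing over ZF, relative constructibility and the $\Delta$-system lemma.

**Conventions.** Let $V$ be a countable transitive model of ZFC + $V=L$. Ordinals and classes are those of $V$, and choices in $V$ are made using $<_L$. A generic for a class poset meets all dense classes definable over $V$ with parameters. Each axiom of the final model requires only finitely many axioms in $V$, so the usual reflection argument gives relative consistency.

A *word* is a finite sequence. For words $a_1,\dots,a_n$, let $\langle a_1,\dots,a_n\rangle$ be the word listing $n$, then their lengths, then their letters. This operation is injective. Letters are identified with one-letter words.

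## 2. Systems

Work in a model $N$ of ZF. Fix:

- a set $U$ of *points*, with an ideal of *bounded* subsets containing the singletons;
- a nonempty set $X$ of *labels*, and a symbol $\bot\notin X$;
- the set $A$ of words over some alphabet containing $\omega$.

A set is *small* if it injects into $A$. We also allow a *degenerate case*, in which there are no points and "small" means finite.

A **system** is a set $W$ of *events*, partitioned into *cells*. Distinct events in the same cell *conflict*. Each event $e$ has a set ${\downarrow}e\subseteq W$ of *prerequisites*, with $e\in{\downarrow}e$, and with ${\downarrow}e'\subseteq{\downarrow}e$ whenever $e'\in{\downarrow}e$.

For each point $z$, the set $\{z\}\times(X\cup\{\bot\})$ is a cell. Its members are *label events* and have no prerequisites besides themselves. The event $(z,\bot)$ is *negative*. All other cells, and their events, are *proper*. Each proper cell has a finite set of points, written $\operatorname{pt}(e)$ for any event $e$ in the cell.

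For $t\subseteq W$, let $\operatorname{fld}t$ be the set of points having a label event in $t$. Let $\operatorname{dom}t$ be the set of points having a non-negative one. Call $t$ a **configuration** if it is closed under prerequisites, is conflict-free, has bounded field, and is small after its negative events are removed. We require of a system that:

1. every ${\downarrow}e$ is a configuration;
2. $\operatorname{pt}(e)\subseteq\operatorname{dom}{\downarrow}e$ for proper $e$;
3. some ordinal-valued function on cells gives each $e'\in{\downarrow}e\setminus\{e\}$ a smaller value than $e$.

The pointwise least function in (3) is the *stage*. Note that a finite conflict-free union of configurations is a configuration.

An event $e$ is **pending over** a configuration $t$ if $e\notin t$ and $t\cup{\downarrow}e$ is conflict-free. Let $W/t$ be the set of pending events, with the induced cells and with prerequisites ${\downarrow}e\setminus t$.

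A *rooted system* is a pair $(W,r)$ with $r$ a configuration. A **morphism** $(W,r)\to(W',r')$ is a pair $(\bar r,h)$ such that:

- $\bar r\supseteq r$ is a configuration with the same label events as $r'$, called the *consumed configuration*;
- $h:W/\bar r\to W'/r'$ is an injection that fixes label events, maps each cell onto a cell, and maps the prerequisites of $e$ onto those of $h(e)$.

For $t'\supseteq r'$ put $h^*t'=\bar r\cup h^{-1}[t']$. Because $h$ maps cells *onto* cells, the following hold for each configuration $t'\supseteq r'$:

- $h^*t'$ is a configuration with the same label events as $t'$, and $h$ restricts to a morphism $(W,h^*t')\to(W',t')$.
- If $t\supseteq h^*t'$ is a configuration, then $t'\cup h[t\setminus\bar r]$ is a configuration whose pullback is $t$.

The first fact lets us compose morphisms: $(\bar r,h)$ followed by $(\bar r',h')$ is $(h^*\bar r',h'h)$.

The configurations containing $r$, ordered by extension, form a forcing. Call $G\subseteq W$ *generic* if it is the union of an $N$-generic filter. That filter then consists of all configurations $t$ with $r\subseteq t\subseteq G$. By the second fact, $h^*$ takes generics to generics.

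## 3. Contexts and worlds

By recursion on $\alpha$ we define a small category $\mathcal C_\alpha\in V$ of *standard contexts of height* $\alpha$. Let $\mathbb P_\alpha$ be the poset of finite paths in $\mathcal C_\alpha$, ordered by end-extension. A generic path
$$\Gamma:\quad c_0\to c_1\to c_2\to\cdots$$
will determine an **$\alpha$-world** $\mathbf S=(S_\beta)_{\beta\le\alpha}$. Here $S_\beta$ is a set of *realizations* of contexts of height $\beta$. A realization of such a context $c$ has the form $s=(c,(G^s_\gamma)_{\gamma<\beta})$. All these objects restrict to smaller heights.

At height $0$ there is one context, one arrow and one realization.

### 3.1. Data attached to a world

Put $M_\alpha=L(\mathbf S)$, computed in $V[\Gamma]$. It is a model of ZF, and $M_0=V$.

A **term** $\tau\in V$ specifies a formula, an ordinal $\eta$ and finitely many ordinal parameters. Its value $\tau(s)$ is the set so defined in $L_\eta(\mathbf S)$ from $\mathbf S$ and $s$, or $\emptyset$ if the definition fails. These values are called *$s$-definable*. By reflection and the forcing theorem, any definition in $M_\alpha$ from $\mathbf S$, $s$ and parameters in $V$ is given by one term, uniformly for the realizations of a given context in all worlds.

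A statement holds **always over $c$** if it holds for every realization of $c$ in every world of its height. This is expressible in $V$ by set forcing.

*Level-$0$ systems* are the degenerate systems of $V$, and we put $D(s)=\emptyset$ at height $0$. For $\alpha>0$, *level-$\alpha$ systems* are the systems of $M_\alpha$ for the following data.

**Points.** For a realization $s$ of height $\alpha$, let
$$D(s)=\Big\{f\in M_\alpha\cap\prod_{\beta<\alpha}\mathcal P(U_\beta):\ f(\beta)\in M_\beta[G^s_\beta]\text{ for all sufficiently large }\beta<\alpha\Big\}.$$
In this formula read $U_0=\omega$. If $\alpha$ is a successor, the last condition concerns only $\beta=\alpha-1$. Put $U_\alpha=\bigcup_{s\in S_\alpha}D(s)$. A set is bounded if it is contained in some $D(s)$. Points of different levels are distinct, and none is a natural number.

**Labels.** Put $X_\alpha=(V_{\omega_1^V+\alpha})^{M_\alpha}$.

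**Words.** For $0<\beta<\alpha$, all the sets $G^s_\beta$ in the world will have the same label events. Put $Z_\beta=\operatorname{dom}G^s_\beta$. Let $A_\alpha$ be the set of words over $\omega\cup Z_{<\alpha}$, where $Z_{<\alpha}=\bigcup_{0<\beta<\alpha}Z_\beta$.

Sizes at level $\alpha$ are measured in $V[\Gamma]$. Choose an infinite cardinal $\nu_\alpha\ge|\mathbb P_\alpha|$ of $V$ that is forced to bound the sizes of $S_\alpha,U_\alpha,X_\alpha$ and $A_\alpha$. Put $\mu_\alpha=(2^{\nu_\alpha})^V$. Counting names gives $\mu_\alpha^{\nu_\alpha}=\mu_\alpha$ in $V[\Gamma]$. Put $\mu_0=\omega$.

### 3.2. Contexts and arrows

A **context** of height $\alpha$ is a sequence $c=(c_\beta)_{\beta<\alpha}\in V$ of terms whose proper initial segments are contexts and which satisfies two conditions.

**(C1)** Always over $c{\restriction}\beta$, the value $c_\beta(s)$ is a rooted level-$\beta$ system $(W,r)$. Its cells have size at most $\mu_\beta$, and $\operatorname{fld}r=D(s)$.

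The members of $\operatorname{dom}r$ are the *root points*.

**(C2)** There is an **addressing** of $c$. This is a sequence of terms whose $\beta$-th member, always over $c{\restriction}\beta$, assigns

- to each root point a word in $A_\beta$;
- to each proper cell, and hence to its events, a word whose letters are the points of the cell together with some members of $\omega\cup Z_{<\beta}$.

For every configuration $t\supseteq r$, the following objects must have pairwise distinct addresses: the proper events in $t$, the proper events in $G^s_\gamma$ for $\gamma<\beta$, and the root points of all levels $\le\beta$.

An **arrow** $u:c\to d$ between contexts of the same height is a sequence of terms with the following property. Always over $d{\restriction}\beta$, the value $u_\beta(s)$ is a morphism
$$(\bar r,h):c_\beta(u^*s)\longrightarrow d_\beta(s).$$
The *pullback* $u^*s$ is defined along with this, by applying $h^*$ at each level. Arrows that always agree are identified, and arrows compose levelwise. They need not respect addresses. Since $h\in M_\beta$,
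$$D(u^*s)\subseteq D(s).\tag{1}$$

A context is *standard* if its proper events at level $\beta$ always lie in a fixed tagged copy of $\mathcal P(S_\beta)\times\mu_\beta^+$, and each of its terms is the least one with its values. Standard contexts and their arrows form the small category $\mathcal C_\alpha$. The recursion uses only these. Afterwards the same clauses define arbitrary contexts and their realizations.

To *pad* a set of events to $D(s)$ is to add $(z,\bot)$ for every $z\in D(s)$ outside its field. A level is *trivial* if it has no proper events and no root points. Every context extends to any greater height by trivial levels.

**Base change.** An arrow $c{\restriction}\beta\to a$ extends to an arrow $c\to c'$ with $c'{\restriction}\beta=a$. At levels $\ge\beta$, use the systems of $c$ at the pulled-back realization, pad their roots using (1), and take identity maps on pending events. To address $c'$, replace each address $p$ coming from $a$ by $\langle0,p\rangle$, and each coming from $c$ by $\langle1,p\rangle$. This preserves standardness once least terms are chosen.

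Consequently restriction $\mathbb P_\alpha\to\mathbb P_\beta$ is a projection of forcings. Generic paths restrict to generic paths. Since $V$ is countable, a generic path of height $\beta$ also lifts to one of height $\alpha$, extending any given lift of an initial segment.

### 3.3. Realizations

Let $\Gamma$ be generic, with composite arrows $u_{nm}:c_n\to c_m$. We define realizations $s_n$ of $c_n$ level by level. Given all $s_n{\restriction}\beta$, let $G^{s_n}_\beta$ be the increasing union, over $m\ge n$, of the configurations consumed by $u_{nm}$ at level $\beta$. Then $u_{nm}^*s_m=s_n$.

The **realizations** of a context $c$ are the objects $u^*s_n$ for arrows $u:c\to c_n$. Let $S_\alpha$ be the set of realizations of standard contexts.

Any two realizations are pullbacks of a common $s_n$. Hence they have the same label events, and the bounded sets form an ideal by (1). This completes the recursion.

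We also use *height $\infty$*. Such a context has a level for every ordinal and is trivial from some level on. These contexts and their arrows are coded by sets. The class poset $\mathbb P_\infty$ projects onto every $\mathbb P_\alpha$, and realizations are defined as above.

**Lemma 1.** Let $\Gamma$ be a generic path of height $\lambda\le\infty$, and let $\alpha\le\lambda$ be an ordinal.

(a) Every realization of a standard context is the initial realization of a generic path giving the same world.

(b) If $M_\alpha\models\varphi(s_n{\restriction}\alpha)$, then for all large $m$, the statement $M_\alpha\models\varphi(u_{nm}^*x)$ holds always over $c_m{\restriction}\alpha$. Here $x$ denotes the realization, and $\varphi$ may mention the world and parameters in $V$.

(c) Every element of $M_\alpha$ is $(s_n{\restriction}\alpha)$-definable for all large $n$.

*Proof.* The poset of extensions of a finite path depends only on its last vertex. So deleting or prepending finitely many arrows preserves genericity. By induction on levels, it also preserves the world. For (a), if $s=u^*s_n$, prepend $u$ to the tail starting at $c_n$.

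For (b), a finite path ending in $c_m{\restriction}\alpha$ forces the statement. By (a), any realization of $c_m{\restriction}\alpha$ starts a generic path giving its world. Prepend the finite path to that one.

For (c), every element of $L(\mathbf S)$ is definable from $\mathbf S$, ordinals and finitely many members of the transitive closure of $\mathbf S$. Each such member is definable from $\mathbf S$, ordinals, a realization, and elements of earlier models. Realizations are pullbacks of restrictions of some $s_n$, so induction applies. ∎

The next lemma is the first use of addresses.

**Lemma 2.** At level $\beta$ of any context, $r\cup(W/r)$ always has size at most $\mu_\beta$. Every context is isomorphic to a standard one.

*Proof.* Suppose $\beta>0$ and omit subscripts. Configurations have size at most $\nu$, and there are at most $\nu$ label events and possible addresses. If the bound fails, then $\mu^+$ pending proper events have the same address.

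Apply the $\Delta$-system lemma to the sets of cells met by their prerequisites. On the kernel, there are at most $\mu^\nu=\mu$ possibilities for the prerequisites. Thus two of these events $e\ne e'$ have ${\downarrow}e\cup{\downarrow}e'$ conflict-free. The configuration $r\cup{\downarrow}e\cup{\downarrow}e'$ contradicts (C2). At level $0$ the same argument applies to finite configurations and countable cells.

To standardize a context, proceed level by level and discard the proper events outside $r\cup(W/r)$. For each remaining proper event $e$, take the least term $\tau$ defining it from some member of $S_\beta$. Such a term exists by Lemma 1(c). The terms used have order type less than $\mu_\beta^+$. Rename $e$ by the set $\{x\in S_\beta:\tau(x)=e\}$ and the position of $\tau$. This is a uniformly definable injection, and it gives mutually inverse arrows. ∎

We may therefore let any context occur in a path, by tacitly using its standard copy.

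**Lemma 3.** Let $c$ have height $\lambda>\beta$.

(a) For every realization $s$ of $c$, the set $G^s_\beta$ is generic over $M_\beta$ for $c_\beta(s{\restriction}\beta)$.

(b) Let $x$ realize $c{\restriction}\beta$, and let $t$ be a configuration of $c_\beta(x)$ containing the root. In some $\lambda$-world extending the given world, $x$ extends to a realization $s$ of $c$ with $t\subseteq G^s_\beta$.

*Proof.* For (b), take a generic path of height $\beta$ starting from $x$. By Lemma 1 it reaches a context $a$ over which there are terms for $t$ and for an injection of $\operatorname{dom}t$ into $A_\beta$. We can arrange that these terms always have the stated properties, and that $\operatorname{fld}t\subseteq D(y)$ for every realization $y$ of $a$.

Base change $c$ to $a$, and replace the root at level $\beta$ by the padding of $t$, padding the higher roots accordingly. Address the new root points using the injection and a fresh tag. This gives an arrow out of $c$ whose consumed configuration always contains $t$. Lift the rest of the path generically.

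For (a), by Lemma 1 it suffices to consider $s=s_0$ and a term, over some $c_m{\restriction}\beta$, for a dense set $E$ of its configurations. Some $p\in E$ extends the configuration consumed by $u_{0m}$. By Section 2, $p$ is the pullback of a configuration $t$ of $c_m$. The construction above extends the path so that it always consumes a member of $E$. Such paths are therefore dense. ∎

**Lemma 4.** For $\alpha>0$, the set $U_\alpha$ is unbounded. The labelling $Z_\alpha\to X_\alpha$ is surjective.

*Proof.* We use induction on $\alpha$. Given a context $c$ of height $\alpha$, add cells as follows, keeping the roots up to padding.

- At level $0$, add a cell $\{(z,0),(z,1)\}$ for each $z\in\omega$.
- At level $\beta>0$, add for each $z\in U_\beta$ a cell with point $z$ and events $(z,x,b)$, where $x\in X_\beta$ and $b<2$. The only other prerequisite of $(z,x,b)$ is $(z,x)$.

Give the new cell the address $\langle1,z\rangle$, and tag the old addresses by $0$. Let $\sigma$ realize the new context, with pullback $s$. Let $f(\beta)$ be the set of $z$ given the bit $1$ by $G^\sigma_\beta$.

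Consider a configuration $t$ of the new level-$\beta$ system and a name $\dot y$ for the old forcing. By induction there is $z\notin\operatorname{fld}t$. At level $0$, take instead a $z$ whose cell $t$ does not meet. Extend the old part of $t$ to decide $z\in\dot y$ and, if $\beta>0$, to put $z$ in its domain. Then give $z$ the opposite bit. By genericity $f(\beta)\notin M_\beta[G^s_\beta]$, so $f\in D(\sigma)\setminus D(s)$.

Every generic path makes such an extension infinitely often, so $U_\alpha$ is unbounded. Hence any level-$\alpha$ configuration can be extended to use any given label. ∎

We need one more piece of notation. Suppose $e$ is a proper event at level $\beta>0$ whose points have addresses. In the address of $e$, replace each level-$\beta$ point with address $p$ by $\langle1,p\rangle$, and every other letter $x$ by $\langle0,x\rangle$. The tuple of the resulting words is the **code** of $e$, an element of $A_\beta$. Codes give the following smallness criterion.

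**(†)** At a positive level, let $r$ be conflict-free, closed under prerequisites and of bounded field. Suppose its proper events have distinct addresses, and the points of $\operatorname{dom}r$ have distinct addresses in $A_\beta$. Then $r$ is a configuration.

## 4. Products

A context is **complete at level $\beta$** if it always has no pending proper event $e\in W/r$ at that level with $\operatorname{pt}(e)\subseteq\operatorname{dom}r$. It is **complete** if it is complete at every positive level. Nothing is required at level $0$.

Say that $c'$ **enlarges** $c$ if, level by level:

- $W\subseteq W'$, and every cell of $W$ is a cell of $W'$, with the same points and prerequisites;
- $r\subseteq r'$, with equality at level $0$.

Here $(W,r)$ is evaluated at the pullback along the arrow given by the inclusions, with consumed configurations $r'\cap W$. This pullback sends $G$ to $G\cap W$. Enlargement is transitive and preserves stages.

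The *level* of a word is the largest level of a point in it, or $0$ if it contains none. A **request** over $c$ is a triple $q=(u,\gamma,\iota)$. Here $u:c\to d$ is an arrow to a standard context, $\gamma$ is a level of $c$, and $\iota$ is a term. Always over $d{\restriction}\gamma$, its value must be a word of level $\gamma$ whose letters lie in $\omega\cup Z_{<\gamma}$ or are level-$\gamma$ root points of $d$.

Let $s$ realize $c{\restriction}\gamma$. A **ticket** for $q$ over $s$ is a pair $w=(q,x)$, where $x$ realizes $d{\restriction}\gamma$ and $u^*x=s$. Its *index* is $i(w)=\iota(x)$. Write $\bar r_w$ for the configuration consumed by $u_\gamma(x)$.

**Lemma 5 (Products).** Let $c$ be complete of height $\lambda\le\infty$. Let $\Delta\in V$ be a set of requests over $c$, with at most $\mu_\gamma$ of each level $\gamma$. There is an enlargement $\Pi$ of $c$ with the following properties. Let $\alpha\le\lambda$, let $\sigma$ realize $\Pi{\restriction}\alpha$, and let $s$ be its pullback.

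(a) For $\gamma<\alpha$, each ticket $w$ over $s{\restriction}\gamma$ for a request in $\Delta$ is a level-$\gamma$ event of $\Pi$, with ${\downarrow}w=\bar r_w\cup\{w\}$. Its cell consists of the tickets with the same index. Call $w$ *selected* if $w\in G^\sigma_\gamma$.

(b) Let $w=(q,x)$ be selected, where $q$ has arrow $u:c\to d$. Then $x$ extends to a realization $s_w$ of $d{\restriction}\alpha$ with $u^*s_w=s$. These realizations commute with restriction. For $\alpha<\infty$, the family $(s_w)$ is uniformly $\sigma$-definable.

(c) For $\alpha<\infty$ and selected $w\ne w'$,
$$D(s_w)\subseteq D(\sigma),\qquad D(s_w)\cap D(s_{w'})=D(s).$$

*Proof.* We construct $\Pi$ and prove the assertions by simultaneous induction on the height.

*The system at level $\beta$.* Let $\sigma$ realize $\Pi{\restriction}\beta$, with pullback $s$, and put $(W,r)=c_\beta(s)$. Consider two kinds of ticket:

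- tickets selected at lower levels, for which $s_w$ is given by induction;
- all level-$\beta$ tickets $w=(q,x)$ over $s$ with $q\in\Delta$, for which we put $s_w=x$.

For either kind, evaluate the request's arrow at $s_w$ to obtain a level-$\beta$ morphism
$$(\bar r_w,h_w):(W,r)\to(W_w,r_w).$$
Put $b_w=\bar r_w$ for the first kind and $b_w=\bar r_w\cup\{w\}$ for the second.

Let $W^\Pi$ be the disjoint union of $W$, the level-$\beta$ tickets, and the pairs $(w,e)$ with $e\in(W_w/r_w)\setminus\operatorname{ran}h_w$. Define $k_w:W_w/r_w\to W^\Pi$ to be $h_w^{-1}$ on $\operatorname{ran}h_w$ and $e\mapsto(w,e)$ elsewhere.

Tickets have the cells and prerequisites stated in (a). The events $(w,e)$ and $(w,e')$ share a cell when $e$ and $e'$ do, and
$${\downarrow}(w,e)=b_w\cup k_w[{\downarrow}e\setminus r_w].$$
The points of a ticket are the level-$\beta$ points in its index. The points of $(w,e)$ are these together with $\operatorname{pt}(e)$.

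To rank the cells, put the old cells first, then the ticket cells, then the others according to their stages in $W_w$. Ticket cells have size at most $\mu_\beta\cdot|S_\beta|=\mu_\beta$. Thus $W^\Pi$ is a system with cells of the permitted size. By construction
$$(r_w,k_w):(W_w,r_w)\to(W^\Pi,b_w)\tag{2}$$
is a morphism, and $k_wh_w$ is the identity.

*The root.* Let $r^\Pi$ be the union of $r$ and all $\bar r_w$ for tickets of the first kind, padded to $D(\sigma)$. At level $0$ this is $r$.

At positive levels, (c) shows that the fields of $\bar r_w$ and $\bar r_{w'}$ meet in $D(s)=\operatorname{fld}r$. So their label events do not conflict. Suppose proper events $e\in\bar r_w$ and $e'\in\bar r_{w'}$ share a cell. Its points lie in $\operatorname{dom}\bar r_w\cap\operatorname{dom}\bar r_{w'}=\operatorname{dom}r$. Completeness gives $e,e'\in r$, so $e=e'$. Thus $r^\Pi$ is conflict-free.

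*Addresses.* Fix addressings of $c$ and of the contexts occurring in $\Delta$. Replace each old address $p$ by $\langle0,p\rangle$. Give a ticket $w$ the address $\langle1,i(w),\langle0\rangle\rangle$. An event $(w,e)$, or a new root point coming from $r_w$, receives $\langle1,i(w),\langle1,p\rangle\rangle$, where $p$ is its original address.

The root points now have distinct addresses. So do the proper events of $r^\Pi$, since any two lie in a configuration of $W$ containing $r$. By (†), $r^\Pi$ is a configuration.

To check (C2), fix a configuration $t\supseteq r^\Pi$. For each index, at most one ticket $w$ lies in $t$ or has been selected earlier. The new objects with that index, other than $w$, correspond injectively to objects listed in (C2) for $s_w$ and $k_w^*t$. Their addresses are therefore distinct. The old objects are handled by (C2) for $s$ and $t\cap W$.

This defines $\Pi$. If $\lambda=\infty$, it is eventually trivial because $\Delta$ is a set.

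*Proof of (b).* Let $w=(q,x)$ be selected at level $\gamma$. Extend $x$ by putting
$$G^{s_w}_\beta=k_w^*G^\sigma_\beta\qquad(\gamma\le\beta<\alpha).$$
This is uniformly definable, and $u^*s_w=s$. We must show that $s_w$ is a realization.

Take a generic path of height $\alpha$ giving the world. For large $n$ there are arrows $a:\Pi{\restriction}\alpha\to c_n$ and $v:d{\restriction}\gamma\to c_n{\restriction}\gamma$ such that $\sigma=a^*s_n$, $x=v^*(s_n{\restriction}\gamma)$, and $a$ consumes $w$. By Lemma 1(b), we may assume that, for every realization $y$ of $c_n{\restriction}\gamma$ in every world, $(q,v^*y)$ is a ticket consumed by $a_\gamma(y)$.

Define an arrow $d{\restriction}\alpha\to c_n$ as follows. Below $\gamma$, use $v$. At each level $\beta\ge\gamma$, the configuration consumed by $a$ always contains $b_w$ for this ticket, so we can compose (2) with $a_\beta$. The pullback of $s_n$ along this arrow is $s_w$.

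*Proof of (c).* The inclusions $D(s)\subseteq D(s_w)\subseteq D(\sigma)$ follow from the definition of $s_w$. Fix $\beta<\alpha$ at least as large as the levels of $w$ and $w'$. It suffices to show that any $y\subseteq U_\beta$ belonging to both $M_\beta[G^{s_w}_\beta]$ and $M_\beta[G^{s_{w'}}_\beta]$ belongs to $M_\beta[G^s_\beta]$.

Take names $\dot y,\dot y'$ for $y$ in the two forcings. Some configuration $t\subseteq G^\sigma_\beta$ containing $r^\Pi\cup b_w\cup b_{w'}$ forces their values to be equal. We claim that
$$y=\{z:\text{some configuration }p\supseteq k_w^*t\text{ forces }z\in\dot y\text{ and has }h_w^*p\subseteq G^s_\beta\}.$$
The inclusion $\subseteq$ is clear.

Conversely, suppose $p$ is as displayed but $z\notin y$. Choose $p'\subseteq G^{s_{w'}}_\beta$ containing $k_{w'}^*t$ and forcing $z\notin\dot y'$. Consider
$$t\cup k_w[p\setminus r_w]\cup k_{w'}[p'\setminus r_{w'}].$$
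Its old events all lie in $G^s_\beta$. Its events $(w,e)$ come from $p$, its events $(w',e)$ come from $p'$, and its remaining events lie in $t$. Hence it is a configuration. It extends $t$ and forces the two values to differ, a contradiction. ∎

**Lemma 6.** Let $c$ be complete, and let $\mathcal R$ be a class of requests over $c$ with bounded levels. There is $\Delta\subseteq\mathcal R$, as in Lemma 5, whose product $\Pi$ has the following property.

Take any generic path beginning with $c\to\Pi$, and any word $i$. Suppose that, for arbitrarily large $m$, there is $(u_{0m},\gamma,\iota)\in\mathcal R$ with $\iota(s_m{\restriction}\gamma)=i$. Then the realization of $\Pi$ selects a ticket with index $i$.

*Proof.* Fix a level $\gamma$, and work in a $\mathbb P_\gamma$-generic extension. Consider triples $(x,t,i)$, where $x$ realizes $c{\restriction}\gamma$, the configuration $t$ of $c_\gamma(x)$ contains the root, and $i$ is a possible index of level $\gamma$. By Lemma 2 there are at most $\mu_\gamma$ triples.

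For each triple take the least request in $\mathcal R$, if any, having a ticket $w$ over $x$ with index $i$ and $\bar r_w\supseteq t$. Since $|\mathbb P_\gamma|\le\mu_\gamma$, some $\Delta_\gamma\subseteq\mathcal R$ in $V$, of size at most $\mu_\gamma$, is forced to contain all these requests. Put $\Delta=\bigcup_\gamma\Delta_\gamma$.

Now take a path and a word $i$ as in the statement, and suppose no ticket with index $i$ is selected. By genericity, some configuration $t'\subseteq G^{s_1}_\gamma$ containing the root has no extension containing such a ticket. For large $m$, the configuration consumed by $u_{0m}$ contains $t=t'\cap W$.

By hypothesis, there is therefore a ticket $w$ over $s_0{\restriction}\gamma$ with index $i$ and $\bar r_w\supseteq t$. We can take its request in $\Delta$. Then $t'\cup\bar r_w\cup\{w\}$ is a configuration, a contradiction. ∎

## 5. Complete contexts are dense

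In this section contexts have a fixed ordinal height $\lambda$ and come with addressings. Enlargements must preserve existing addresses.

The *items* of a realization are its root points and the proper events in its generics. They have distinct addresses. In particular, among those proper events whose points are root points, the code determines the event.

Call an addressed context **tidy** if the following always holds: whenever an item has an address $\langle1,j,p\rangle$, the word $j$ is the code of a proper event belonging to a root at a positive level. Any context becomes tidy when all its addresses are tagged by $0$.

A context is *complete at $\beta$ below $\xi$* if the completeness condition at level $\beta$ holds for events of stage less than $\xi$.

**Lemma 7 (Chains).** A well-ordered chain $(c^\eta)\in V$ of tidy enlargements has a tidy common enlargement $c$. Its systems are the unions of the systems, and its roots are the padded unions of the roots. If cofinally many $c^\eta$ are complete at $\beta$ below $\xi$, then so is $c$.

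*Proof.* Proceed level by level. A realization of the union below $\beta$ pulls back to realizations of all $c^\eta{\restriction}\beta$. Evaluate the level-$\beta$ terms there, take unions and pad. Existing cells, prerequisites and stages never change, so the union is a system with cells of the permitted size.

Any two events or root points already occur in one $c^\eta$. The root is therefore conflict-free, and (†) shows that it is a configuration. At level $0$ it is constant. The same observation proves (C2) and tidiness.

Finally, suppose $e$ is pending in the union and all its points are root points. There are only finitely many such points, so the same is true of $e$ in all sufficiently late $c^\eta$. ∎

**Lemma 8.** Let $c$ be tidy and $0<\beta<\lambda$. Suppose $c{\restriction}\beta$ is complete and $c$ is complete at $\beta$ below $\xi$. Then $c$ has a tidy enlargement $c'$ with the same systems at levels $\ge\beta$ and with the following property. If $r,r'$ are the old and new roots at level $\beta$, then no proper event of stage $\xi$ with points in $\operatorname{dom}r$ is ever pending over $r'$.

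*Proof.* Call a proper level-$\beta$ event *due* if it has stage $\xi$, is pending over $r$, and has its points in $\operatorname{dom}r$. Let $J\subseteq A_\beta$ be the set of codes of due events.

Let $\mathcal R$ consist of those requests $(u:c{\restriction}\beta\to d,\gamma,\iota)$ for which there are terms $e,g$ such that, always over $d$, with realization $x$:

- $e(x)$ is due in $c_\beta(u^*x)$ and has code $\iota(x{\restriction}\gamma)$;
- $\operatorname{fld}{\downarrow}e(x)\subseteq D(x)$;
- $g(x)$ injects $\operatorname{dom}{\downarrow}e(x)$ into $A_\beta$.

Fix such terms for each request, and let $\Pi$ be given by Lemma 6. By Lemma 1, every $j\in J$ satisfies the hypothesis of Lemma 6. So in a realization $\sigma$ of $\Pi$, the indices of selected tickets are exactly the members of $J$. Evaluating $e$ and $g$ at the corresponding realizations $s_w$ gives a uniformly $\sigma$-definable family $(e_j,g_j)_{j\in J}$.

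Put $c'{\restriction}\beta=\Pi$. At level $\beta$, keep the system and let $r'$ be the padding of
$$r\cup\bigcup_{j\in J}{\downarrow}e_j$$
to $D(\sigma)$. Above $\beta$, keep the systems and pad the roots.

*The new root is conflict-free.* Let $j\ne j'$. By Lemma 5(c), the fields of ${\downarrow}e_j$ and ${\downarrow}e_{j'}$ meet inside $\operatorname{fld}r$, where both agree with $r$. Suppose proper events $e\in{\downarrow}e_j$ and $e'\in{\downarrow}e_{j'}$ conflict. Both are then pending over $r$, and their points lie in $\operatorname{dom}r$. Completeness below $\xi$ implies that they have stage at least $\xi$. Hence $e=e_j$ and $e'=e_{j'}$. But events in one cell have the same code, contradicting $j\ne j'$.

*Addresses.* Temporarily tag all addresses of $c$ by $0$. Address the new objects of $\Pi$ as in Lemma 5. Give a new root point $z\in\operatorname{dom}{\downarrow}e_j$ the address $\langle1,j,\langle2,g_j(z)\rangle\rangle$. By (†), $r'$ is a configuration, and this addressing shows that $c'$ is a context.

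Now remove the temporary tags. This could only create a clash between an old and a new address. By Lemma 3(b), such a clash would occur between two items of a full realization of $c'$. The new item has an address $\langle1,j,p\rangle$, where $j$ is the code of $e_j$. In the pullback to $c$, the event $e_j$ is an item outside the roots. So $j$ is not the code of a root event of $c$. By tidiness, no old item has this address.

Thus the old addresses can be preserved. Since each $e_j$ belongs to $r'$, the context $c'$ is tidy.

Finally, suppose an event $e$ as in the statement is pending over $r'$. It is due, so it has the same code, and hence the same address, as some $e_j\ne e$. The configuration $r\cup{\downarrow}e\cup{\downarrow}e_j$ contradicts (C2). ∎

**Proposition 9.** Every context, of any height $\le\infty$, has an arrow to a complete context.

*Proof.* First let the height be an ordinal $\lambda>0$. We prove the following for $1\le\beta\le\lambda$, by induction on $\beta$ and then on $\xi$. When $\beta=\lambda$, only $\xi=0$ is considered.

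> $H(\beta,\xi)$: Every tidy context has a tidy enlargement, with the same systems at levels $\ge\beta$, that is complete at all positive levels below $\beta$ and complete at $\beta$ below $\xi$.

The statement $H(1,0)$ is trivial. For $H(\beta+1,0)$, apply $H(\beta,\xi)$ with $\xi$ bounding the level-$\beta$ stages of the given context in all worlds. Such a bound exists because $\mathbb P_\beta$ is a set.

For $H(\beta,0)$ with $\beta$ a limit, apply $H(\gamma,0)$ successively for $0<\gamma<\beta$. Use Lemma 7 at limit steps and at the end. For $H(\beta,\xi)$ with $\xi$ a limit, do the same with $H(\beta,\zeta)$ for $\zeta<\xi$.

For $H(\beta,\xi+1)$, alternate $H(\beta,\xi)$ and Lemma 8 for $\omega$ steps, and take the union. By Lemma 7 it is complete at the positive levels below $\beta$, and at $\beta$ below $\xi$. Suppose a proper event of stage $\xi$ has its points in the final root. They enter the root at a finite step. After the next application of Lemma 8, the event is no longer pending.

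Now $H(\lambda,0)$ gives the result. At height $\infty$, complete an initial segment beyond which the context is trivial, and use base change. ∎

## 6. The model

Fix a $\mathbb P_\infty$-generic path, and put
$$M=\bigcup_\alpha M_\alpha.$$
This is an increasing union of transitive models of ZF with the ordinals of $V$. It therefore satisfies Extensionality, Foundation, Pairing, Union and Infinity.

We need a forcing relation for $M$. A *name over $c$* is a term together with an ordinal $\alpha$, evaluated in $M_\alpha$ at $s{\restriction}\alpha$. Names are transported along arrows by composing with pullback. Define:

- $c\Vdash\varphi$, for atomic $\varphi$, if $\varphi$ holds always over a sufficiently long initial segment of $c$;
- $c\Vdash\varphi\wedge\psi$ if it forces both;
- $c\Vdash\neg\varphi$ if there is no arrow $c\to d$ with $d\Vdash\varphi$;
- $c\Vdash\exists y\,\varphi(y)$ if $c\Vdash\varphi(\tau)$ for some name $\tau$.

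For each formula, this relation is definable in $V$ and preserved along arrows.

Along any generic path, a statement is true in $M$ exactly when some $c_n$ forces it. This follows by induction on formulas, using Lemma 1(b) for atomic formulas, genericity for negation, and Lemma 1(c) for quantifiers. By Lemma 1(a), a statement forced by $d$ is consequently true in $M$ at *every* realization of $d$ in our world.

**Proposition 10.** Let $\alpha>0$, let $a\in M$, and let $\varphi$ be a formula. Then
$$B=\{i\in A_\alpha:M\models\exists y\,\varphi(i,y,a)\}$$
belongs to $M_\alpha$. Moreover, there is a function $F\in M$ on $B$ such that $M\models\varphi(i,F(i),a)$ for all $i\in B$.

*Proof.* The parameter $a$ has a name $\dot a$ over some context on the path. For a complete context $c$ extending that one, let $\mathcal R$ be the class of requests $(u:c\to d,\gamma,\iota)$ with $\gamma<\alpha$ such that $d$ forces $\exists y\,\varphi(\iota,y,\dot a)$ or its negation. Call the request *positive* in the first case.

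Take $\Delta$ and $\Pi$ from Lemma 6. By Proposition 9 and genericity, our path contains a step $c\to\Pi$ of this form. Let $\sigma$ be its realization of $\Pi$.

Let $i\in A_\alpha$ have level $\gamma$. For all large $m$, the word $i$ is $(s_m{\restriction}\gamma)$-definable, its level-$\gamma$ points are root points, and $c_m$ decides the statement in question. By Lemmas 1(b) and 6, there is a selected ticket $w_i$ with index $i$. It is unique.

The realization $s_{w_i}$ evaluates the request's term $\iota$ as $i$ and the transported name $\dot a$ as $a$. Hence $i\in B$ exactly when the request of $w_i$ is positive. The tickets $w_i$ are read from $\sigma{\restriction}\alpha$, and the set of positive requests in $\Delta$ belongs to $V$. So $B\in M_\alpha$.

For each positive $q\in\Delta$, choose in $V$ a witnessing name $\tau_q$. Let $F(i)$ be the value of $\tau_q$ at $s_{w_i}$, where $q$ is the request of $w_i$. Some ordinal $\delta\ge\alpha$ bounds the heights of these names. By Lemma 5(b), $F\in M_\delta$. ∎

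**$M$ satisfies ZF + PAx.** Let $x\in M$ be nonempty. For large $\beta$ we have $x\in M_\beta$ and $x\subseteq X_\beta$. By Lemma 4 there is a surjection $\pi:Z_\beta\to x$ in $M_{\beta+1}$. Regard $Z_\beta$ as a subset of $A_{\beta+1}$.

If $y\subseteq x$ is definable over $M$ with parameters, then $\pi^{-1}[y]\in M_{\beta+1}$ by Proposition 10. So $y\in M_{\beta+1}$. This proves Separation. It also proves Power Set, since $\mathcal P(x)\cap M=\mathcal P(x)^{M_{\beta+1}}$.

Suppose $M\models\forall v\in x\,\exists y\,\varphi(v,y)$. Proposition 10 gives $F\in M$ with $\varphi(\pi(z),F(z))$ for all $z\in Z_\beta$. Its range witnesses Collection. Thus $M\models\mathrm{ZF}$.

Proposition 10 also gives a choice function for every $Z_\beta$-indexed family of nonempty sets in $M$. So $Z_\beta$ is projective in $M$ and covers $x$. The empty set is projective, so $M\models\mathrm{PAx}$.

It remains to show that choice fails.

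**Lemma 11.** Let $s$ realize a complete context $c$ of ordinal height $\alpha>0$. Every $s$-definable subset of $\omega$ belongs to $V[G^s_0]$.

*Proof.* Let $y=\tau(s)\subseteq\omega$. We claim that $n\in y$ exactly when there is an arrow $u:c\to d$, with $d$ standard, such that:

- the configuration consumed by $u$ at level $0$ is contained in $G^s_0$;
- $n\in\tau(u^*x)$ always over $d$.

This defines $y$ in $V[G^s_0]$.

If $n\in y$, Lemma 1(b) provides such an arrow. Conversely, suppose such a $u$ exists but $n\notin y$. Then there is also an arrow $u'$ with the first property and with $n\notin\tau(u'^*x)$ always.

Apply Lemma 5 to the two level-$0$ requests with arrows $u,u'$ and constant indices $0,1$. Their consumed configurations both lie in $G^s_0$, so their tickets belong to a common configuration. By Lemma 3(b), some realization of the product selects both. By Lemma 5(b), its pullback $\tilde s$ to $c$ satisfies both $n\in\tau(\tilde s)$ and $n\notin\tau(\tilde s)$, a contradiction. ∎

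By Proposition 9, our path contains infinitely many complete contexts. So every element of $M$ is $s$-definable for some $s$ as in Lemma 11. By Lemma 2, each $V[G^s_0]$ is an extension by a countable forcing. Hence no real in $M$ collapses $\omega_1^V$, and $\omega_1^M=\omega_1^V$.

Identify the points of level $1$ with subsets of $\omega$. For $\xi<\omega_1$, put
$$Y_\xi=\{z\in Z_1:z\text{ has label }\xi\}.$$
This sequence belongs to $M_2$. Its members are pairwise disjoint, and they are nonempty by Lemma 4.

Suppose it has a choice function $F\in M$. Then $F$ is $s$-definable for a realization $s$ of a complete context of ordinal height at least $2$. Let $r$ be its root at level $1$. Each $F(\xi)$ is $s$-definable, so Lemma 11 gives
$$F(\xi)\in D(s{\restriction}1)=\operatorname{fld}r.$$
Its label is not $\bot$, so $F(\xi)\in\operatorname{dom}r$. But $\operatorname{dom}r$ injects into $A_1=\omega^{<\omega}$ in $M_1$, while $F$ is injective on $\omega_1^M$. This is a contradiction.

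Thus $(Y_\xi)_{\xi<\omega_1}$ has no choice function in $M$, and the Main Theorem is proved. ∎
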